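\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\BR}{\mathbb{R}}
\newcommand{\BQ}{\mathbb{Q}}
\newcommand{\cA}{\mathcal{A}}
\DeclareMathOperator{\dad}{dad}
\DeclareMathOperator{\asdim}{asdim}
\DeclareMathOperator{\dist}{dist}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{defn}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{The dynamic asymptotic dimension of solvable group actions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every free action of a countable virtually solvable group on a finite dimensional compact metrizable space has dynamic asymptotic dimension equal to the Hirsch length of the group. The same formula holds for the Borel asymptotic dimension of free Borel actions and for the asymptotic dimension of box spaces.
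\end{abstract}

\maketitle

\section*{Introduction}

Guentner, Willett and Yu \cite{GWY} defined the dynamic asymptotic dimension of a group action, motivated in part by the covers used to prove the Farrell-Jones Conjecture \cite{BLR}. It measures how many open sets are needed to break the orbits, at any given scale, into uniformly finite pieces (see Definition \ref{dad}). For a free action it is at least the asymptotic dimension of the group, and the main problem is to decide when it is finite.

Conley, Jackson, Marks, Seward and Tucker-Drob \cite[Theorem 1.3]{CJMST} proved finiteness for free actions on zero dimensional spaces when the group has a normal series of the following kind. Each factor is finite, an increasing union of finite characteristic subgroups, or torsion free abelian of finite rank; the top factor may also be a group of uniform local polynomial growth or $\BZ_2\wr\BZ$. This covers solvable groups of finite Pr\"ufer rank. It leaves the problem open for solvable groups in general, and already for $\BZ_2\wr\BZ^2$.

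Let $G$ be a countable virtually solvable group. Its Hirsch length $h(G)\in\{0,1,\dots,\infty\}$ is the sum of the numbers $\dim_{\BQ}(A\otimes\BQ)$, where $A$ runs over the factors of the derived series of a solvable subgroup of finite index. We settle the problem for all such groups (cf. Theorem \ref{main}).

\begin{flushleft}\textbf{Main Theorem} Every free action of $G$ on a nonempty finite dimensional compact metrizable space has dynamic asymptotic dimension $h(G)$.
\end{flushleft}

No assumption is made on the torsion of $G$, and $G$ need not be finitely generated, linear or residually finite. The proof has the following further consequences (cf. Corollaries \ref{borel} and \ref{box}).

\begin{flushleft}\textbf{Corollary} Every free Borel action of $G$ has Borel asymptotic dimension $h(G)$, and its orbit equivalence relation is hyperfinite if $h(G)<\infty$. If $G$ is finitely generated and residually finite, then every box space of $G$ has asymptotic dimension $h(G)$.
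\end{flushleft}

The hyperfiniteness statement answers Weiss's question on amenable groups (see \cite{CJMST}) for free actions of solvable groups of finite Hirsch length. The statement on box spaces was proved for virtually nilpotent groups by Delabie and Tointon \cite{DT}; see \cite{FSW} and \cite{Pi2} for other classes.

\begin{flushleft}\textbf{Remark} Other recent work on these dimensions treats groupoids of polynomial growth \cite{AB}, actions of commutative monoids \cite{SWY}, \cite{WYZ}, and graphs of slow dimension growth \cite{GMRS}. Our argument does not use these results or the finiteness theorem of \cite{CJMST}. It also applies to some non-solvable groups (Corollary \ref{wreath}). It does not reach all elementary amenable groups of finite Hirsch length, it gives no hyperfiniteness for $\BZ\wr\BZ$, and we do not treat non-free actions.
\end{flushleft}

Our strategy resembles the proof by Farrell and Wu \cite{FW} of the Farrell-Jones Conjecture for certain nearly crystallographic groups. Their group acts on the product of a tree and $\BR^n$. They shrink $\BR^n$, send each point to a horizontal flow line, and pull back a long thin cover of the horizontal flow space. We take three analogous steps for an abelian normal subgroup $N$ of $G$. The $N$-orbits replace $\BR^n$, and colored pieces of $G/N$, which we call horizontal flats, replace the flow lines.

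There are two difficulties. The first is that there is no automorphism with which to shrink $N$. The second is more serious. To locate a point in the cover, we must see a flat of radius about $\log^* m$, where $m$ is the number of colors. But a larger flat involves more of $N$ and so seems to need more colors, and the finite subgroups of $N$ can grow faster than any prescribed function (Remark \ref{wild}). We break this circle with a coloring in which the number of colors does not depend on the scale in $N$ (Proposition \ref{scalefree}).

Section \ref{prelim} collects the definitions and the results we quote. Section \ref{color} constructs the coloring, and Section \ref{shrink} shrinks the $N$-orbits. Section \ref{flats} produces the cover of the space of flats and the map into that space. The last section puts these together.

All groups are countable. The letters $S$ and $S_0$ denote finite symmetric subsets of a group which contain $1$, and $S^k$ is the set of products of $k$ elements of $S$. We write $[m]=\{1,\dots,m\}$. Logarithms have base $2$, and $\log^*m$ is the number of times $\log$ must be applied to $m$ to get a number at most $1$.

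\section{Some properties of the dynamic asymptotic dimension}\label{prelim}

We begin with the definitions from \cite{GWY} and \cite{CJMST}, in the form they take for free actions.

\begin{defn}\label{dad}
Let $G$ act freely on a set $X$. A subset $U\subseteq X$ is \textbf{$(S,K)$-bounded} if $g_n\cdots g_1\in K$ whenever $g_1,\dots,g_n\in S$ and the points $x,\,g_1x,\dots,\,g_n\cdots g_1x$ all lie in $U$.

If $X$ is compact and the action is continuous, the \textbf{dynamic asymptotic dimension} $\dad(G\curvearrowright X)$ is the least $d$ such that for every $S$ there are a finite set $K$ and a cover of $X$ by $d+1$ open $(S,K)$-bounded sets. It is $\infty$ if there is no such $d$. The \textbf{Borel asymptotic dimension} of a free Borel action is defined in the same way with Borel sets.
\end{defn}

Arbitrary subsets of $X=G$ give the asymptotic dimension $\asdim G$. By restricting to an orbit, we see that both dimensions are at least $\asdim G$. We quote the following facts.

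\begin{thm}\label{quote}
(1) {\rm\cite{Pi1}} For a free action on a nonempty finite dimensional compact metrizable space, $\dad(G\curvearrowright X)$ is either $\infty$ or $\asdim G$.\\
(2) {\rm\cite[Theorem 1.1]{CJMST}} The Borel asymptotic dimension of a free Borel action on a nonempty standard Borel space is either $\infty$ or $\asdim G$.\\
(3) {\rm\cite[Theorem 1.10]{CJMST}} If a free Borel action of $G$ restricts to an action of finite Borel asymptotic dimension on every finitely generated subgroup, then its orbit equivalence relation is hyperfinite.
\end{thm}

The next lemma identifies $\asdim G$. The averaging in its proof is in the spirit of Sauer's work \cite{Sa}.

\begin{lem}\label{hirsch}
If $G$ is virtually solvable, then $\asdim G=h(G)$.
\end{lem}
\begin{proof}
We may assume that $G$ is solvable. Then $\asdim G\le h(G)$ by \cite[Theorem 3.4]{DS}. The homological dimension of $G$ over $\BR$ is $h(G)$, whether this is finite or not \cite{St}, \cite{KM}. So it suffices to show that if $\asdim G=d<\infty$, then $H_n(G;V)=0$ for all $n>d$ and all $\BR G$-modules $V$.

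Let $C_*$ be the real oriented chain complex of the full simplex on the set $G$. Simplex stabilizers are finite, so $C_*$ is a projective resolution of $\BR$. Give $G$ a proper left invariant metric. A cycle $z\in V\otimes_GC_n$ involves only simplices of diameter at most some $r$. Since $\asdim G=d$, there is a map $f:G\to G$ at bounded distance from the identity which takes at most $d+1$ values on each set of diameter at most $r$.

Put $f_g(u)=g^{-1}f(gu)$. For a simplex $\sigma$, the chain $f_g(\sigma)$ takes only finitely many values as $g$ varies. Let $\Phi(\sigma)$ be their average under a right invariant mean on $G$. Since $f_g(a\sigma)=af_{ga}(\sigma)$, the chain map $\Phi$ is equivariant. It preserves the augmentation, so it induces the identity on $H_n(G;V)$. For $n>d$ it kills every $n$-simplex of diameter at most $r$. Hence $[z]=0$.
\end{proof}

The following notion lets us treat topological and Borel actions together.

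\begin{defn}
A \textbf{$G$-system} is a nonempty set $X$ with a free $G$-action and a $G$-invariant Boolean algebra $\cA$ of subsets, such that for each $g\ne1$ the set $X$ is a finite union of sets $U\in\cA$ with $gU\cap U=\emptyset$.

We write $D(G)\le d$ if, for every $G$-system and every $S$, there are a finite set $K$ and a partition of $X$ into $d+1$ sets from $\cA$, possibly empty, which are $(S,K)$-bounded. Let $D(G)$ be the least such $d$, or $\infty$.
\end{defn}

A free Borel action, with its Borel sets, is a $G$-system by \cite[Proposition 4.6]{KST}. So is an invariant zero dimensional subspace $Z\neq\emptyset$ of a compact metrizable free $G$-space, with the sets that are clopen in $Z$. Indeed, the compact space has a finite open cover by sets $U$ with $gU\cap U=\emptyset$, and on $Z$ this cover shrinks to a clopen partition.

A function from $X$ to a finite set is \emph{measurable} if its fibers lie in $\cA$. A map $p:X\to X$ is \emph{measurable} if $p(x)=u(x)x$ for a measurable function $u$ with values in a finite subset of $G$. Each set or function that we construct on $X$ is determined at $x$ by the values of finitely many measurable functions at the points $gx$, with $g$ in a fixed finite set. It is therefore measurable, and we will not repeat this check.

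\begin{lem}\label{fd}
Suppose that $D(G)\le d$. If $G$ acts freely on a compact metrizable space $X$ of dimension $n$, then $\dad(G\curvearrowright X)<(n+1)(d+1)$.
\end{lem}
\begin{proof}
Choose a countable base of $X$ whose members have boundaries of dimension at most $n-1$. Let $W$ be the union of all translates of these boundaries. Then $X\setminus W$ has dimension at most $0$, and $\dim W\le n-1$ by the countable sum theorem \cite[Theorem 1.5.3]{En}. Repeating this in $W$, we write $X$ as a union of at most $n+1$ invariant zero dimensional subspaces.

Let $Z$ be one of them, and fix $S$. Partition $Z$ into $d+1$ relatively clopen $(S,K)$-bounded sets, with $1\in K$. It is enough to enlarge each such set $V$ to an $(S,K)$-bounded open subset of $X$.

For $O$ open in $Z$, put $O^*=\{x\in X\mid \dist(x,Z)<\dist(x,Z\setminus O)\}$. This is an open set containing $O$. If $x$ lies in finitely many sets $O^*$, then a point of $Z$ which is almost nearest to $x$ lies in all the corresponding sets $O$. Define
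$$U=\bigcap_{g\in SK}g\,(g^{-1}V)^*\ \supseteq\ V .$$
Suppose that $u_0=1$, $u_j\in Su_{j-1}$ and $u_jx\in U$ for all $j\le l$, and that $l$ is the first index with $u_l\notin K$. All these $u_j$ lie in $SK$, so $x\in(u_j^{-1}V)^*$ for all $j\le l$. Hence some $z\in Z$ has $u_jz\in V$ for all $j\le l$. This contradicts the boundedness of $V$.
\end{proof}

\section{Colorings across a normal subgroup}\label{color}

In this section $X$ is a $G$-system, $N$ is a normal subgroup of $G$, and $S$ is fixed. We put
$$N_k=N\cap S^k .$$
Our aim is to color $X$ so that $x$ and $wgx$ get different colors, where $g\notin N$ is fixed and $w$ ranges over the large ball $N_k^R=(N_k)^R$.

\subsection{Basic constructions}
Both lemmas in this subsection are standard. The second is the cover-free family used by Linial \cite{Li}.

\begin{lem}\label{greedy}
Let $F\subseteq G\setminus\{1\}$ be finite and symmetric. There is a measurable $c:X\to[|F|+1]$ with $c(fx)\ne c(x)$ for all $f\in F$ and $x\in X$. There is also a set $Y\in\cA$ with $FY\cap Y=\emptyset$ and $Y\cup FY=X$.
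\end{lem}
\begin{proof}
By the definition of a $G$-system, $X$ has a finite measurable partition into sets $W$ with $FW\cap W=\emptyset$. Go through these sets in order, giving $x$ the least color not yet used on $Fx$. Let $Y$ be the set of points of color $1$.
\end{proof}

Let $\Sigma$ be a finite symmetric set containing $1$. The \emph{$\Sigma$-distance} from $x$ to $y$ is the least $r$ with $y\in\Sigma^rx$. Taking $F=\Sigma^{r}\setminus\{1\}$ in the lemma gives an \emph{$r$-net}: a set $Y\in\cA$ whose points are more than $r$ apart, with $\Sigma^rY=X$.

\begin{lem}\label{linial}
For integers $\mu\ge1$ and $m\ge2$ there are sets $I_1,\dots,I_\ell\subseteq[m]$, with $\ell\le9\mu^2\log m$, such that the following holds. If $a\in[m]$, $P\subseteq[m]\setminus\{a\}$ and $|P|\le\mu$, then some $I_i$ contains $a$ and misses $P$.
\end{lem}
\begin{proof}
Put each element into each $I_i$ independently with probability $1/(\mu+1)$. One set $I_i$ works for a given pair $(a,P)$ with probability at least $1/(e(\mu+1))$, and there are at most $m^{\mu+1}$ pairs. So any $\ell>e(\mu+1)^2\ln m$ will do. The least such integer is at most $9\mu^2\log m$.
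\end{proof}

\subsection{Subgroups of moderate growth}
Let $E_0(k)=k$ and $E_{n+1}(k)=2^{E_n(k)}$. Call a function on the positive integers \emph{tower bounded} if it is bounded by some $E_n$. This class is closed under sums, products, powers and composition. If $\varphi\geq1$ is tower bounded, then $\log^*\varphi(k)\le\log^*k+O(1)$.

\begin{defn}\label{moderate}
The subgroup $N$ has \textbf{moderate growth} in $G$ if for every $S$ there is a tower bounded function $\theta$, with positive integer values, such that
$$|N_k^R|\le R^{\theta(k)}\qquad\text{for all }k\ge1,\ R\ge2 .$$
\end{defn}

\begin{lem}\label{examples}
If $N$ is abelian, or embeds in a Cartesian power of a finite group $H$, then $N$ has moderate growth in $G$.
\end{lem}
\begin{proof}
The set $N_k$ has at most $n=|S|^k$ elements. In the abelian case, $|N_k^R|\le(R+1)^n\le R^{2n}$. In the other case, there are at most $|H|^n$ homomorphisms from $\langle N_k\rangle$ to $H$, and they separate its elements. So $\langle N_k\rangle$ has order at most $|H|^{|H|^n}$.
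\end{proof}

\begin{rem}\label{wild}
For abelian torsion groups, the lemma gives no bound on the order of $\langle N_k\rangle$, and there is none. Consider the following diagonal product of the kind studied in \cite{BZ}. Let $\Delta_k=\langle a_k,b_k\rangle$ be the dihedral group of order $2n_k$, generated by two involutions. Let $G\le\prod_{k\geq1}(\Delta_k\wr\BZ)$ be generated by the shift, the element with $a_k$ at position $0$ for all $k$, and the element with $b_k$ at position $k$ for all $k$. The kernel $L$ of $G\to\BZ$ is locally finite and metabelian, so $h(G)=1$. The abelian normal subgroup $[L,L]$ contains an element of length $O(k)$ and order at least $n_k/2$, and the numbers $n_k$ are arbitrary.
\end{rem}

\subsection{A coloring that does not depend on the scale}

\begin{prop}\label{scalefree}
Suppose that $N$ has moderate growth in $G$. There is a tower bounded function $\varphi$, with positive integer values and depending only on $N$ and $S$, with the following property. For all $g\in S\setminus N$ and all $k,R\ge1$, there is a measurable $c:X\to[\varphi(k)]$ such that
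$$c(wgx)\ne c(x)\qquad\text{for all }w\in N_k^R,\ x\in X .$$
\end{prop}
\begin{proof}
Fix $g$, and let $\chi(k,R)$ be the least number of colors needed. It is nondecreasing in $k$ and $R$, so we may assume that $k\ge2$ and $R\ge5$. Since $1\notin Ng$, Lemma \ref{greedy} gives
\begin{equation}\label{trivial}
2\le\chi(k,R)\le 2|N_k^R|+1\le 3R^{\theta(k)} .
\end{equation}
We claim that
\begin{equation}\label{rec}
\chi(k,R)\le 9\cdot256^{\theta(k)}\,\log\chi(k+2,R^3).
\end{equation}

Put $\Sigma=N_k$ and $\mu=16^{\theta(k)}$. We first find an integer $r$ with $R\le r<R^2$ and $|\Sigma^{4r}|\le\mu|\Sigma^r|$. Let $n$ be least with $4^n\ge R$. If none of the numbers $r=4^iR$ with $0\le i<n$ worked, we would have $|\Sigma^{4^nR}|>\mu^n\ge(4^nR)^{\theta(k)}$, contrary to Definition \ref{moderate}.

Let $Y$ be a $2r$-net for the $\Sigma$-distance, and choose a measurable map $p$ with $p(x)\in Y\cap\Sigma^{2r}x$. For any $z$, the balls $\Sigma^ry$ with $y\in p(\Sigma^rz)$ are disjoint and lie in $\Sigma^{4r}z$. Hence
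\begin{equation}\label{mult}
|p(\Sigma^rz)|\le\mu .
\end{equation}
Moreover $g\Sigma g^{-1}\subseteq N_{k+2}$ and $5r\le R^3$. So for $w\in\Sigma^R$ we have
\begin{equation}\label{move}
p(wgx)\in\Sigma^{2r}\,\Sigma^R\,g\,\Sigma^{2r}p(x)\subseteq N_{k+2}^{R^3}\,g\,p(x).
\end{equation}

Let $c'$ be a coloring for the parameters $(k+2,R^3)$ with $m=\chi(k+2,R^3)$ colors. Put
$$a(x)=c'(p(x)),\qquad P(x)=\{a(wgx)\mid w\in\Sigma^R\}.$$
Then $|P(x)|\le\mu$ by \eqref{mult}, and $a(x)\notin P(x)$ by \eqref{move}. Using Lemma \ref{linial}, let $c(x)$ be the least $i$ such that $I_i$ contains $a(x)$ and misses $P(x)$. If $y=wgx$ with $w\in\Sigma^R$, then $a(y)$ lies in both $P(x)$ and $I_{c(y)}$. Thus $c(y)\ne c(x)$, which proves \eqref{rec}.

It remains to solve the recursion. Choose $n_0$ with $E_{n_0}(k)\ge9\cdot256^{\theta(k)}$ for all $k$, and put
$$A_j=E_{n_0}(k+2j),\qquad z_j=\chi(k+2j,R^{3^j})/A_j^2\qquad(j\ge0).$$
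Since $l+2\le2^l$ for $l\ge2$, we have $\log A_{j+1}\le A_j$. Therefore \eqref{rec} gives
$$z_j\le2+\frac{\log z_{j+1}}{A_j}.$$
If $z_j>4$, it follows that $\log z_{j+1}\ge2(z_j-2)\ge z_j$. So $z_0>4$ would imply $z_j\ge E_j(4)$ for all $j$. On the other hand, for fixed $k$ and $R$, inequality \eqref{trivial} shows that $z_j$ is a tower bounded function of $j$. This is impossible, because $E_j(4)$ eventually exceeds every such function. Hence $z_0\le4$, that is, $\chi(k,R)\le4E_{n_0}(k)^2$.
\end{proof}

\section{Shrinking the fibers}\label{shrink}

We keep the notation of Section \ref{color}, and we assume that every finitely generated subgroup of $N$ is virtually abelian of rank at most $\delta$. Then $|N_k^R|$ lies between two positive constant multiples of $R^{\delta_k}$, where $\delta_k\le\delta$ is the rank of $\langle N_k\rangle$. The sequence $\delta_k$ is nondecreasing, so it is constant for $k\ge k_0$, say.

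In \cite{FW}, one scaling map makes distances in the fiber small at all the heights that matter. In its place we construct $\delta+1$ maps, each of which collapses large tiles to points. At every point, one of them works at all the given heights. The tiles are obtained by ball carving, as in \cite{BY}, but with the radii chosen greedily.

\begin{prop}\label{tiles}
Let $k\ge k_0$ and $\Sigma=N_k$, and let $L\subseteq\langle S\rangle$ be finite. There are an integer $R$ and measurable maps $p_0,\dots,p_\delta:X\to X$ with $p_i(x)\in\Sigma^{3R}x$, such that the sets
$$X_i=\{x\in X\mid p_i\text{ is constant on }\Sigma\gamma x\text{ for each }\gamma\in L\}$$
cover $X$.
\end{prop}
\begin{proof}
Choose $l\ge k$ such that $N_l$ contains $\gamma\Sigma\gamma^{-1}$ and $\gamma^{-1}\Sigma\gamma$ for all $\gamma\in L$. Since $\delta_l=\delta_k$, there is a constant $M$ with $|N_l^{5R}|\le M|\Sigma^{\lfloor R/2\rfloor}|$ for all $R\ge2$. Take a maximal disjoint family of sets $\Sigma^{\lfloor R/2\rfloor}a$ with $a\in N_l^{4R}$. It has at most $M$ members, and the corresponding sets $\Sigma^Ra$ cover $N_l^{4R}$. Thus
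\begin{equation}\label{cover}
\text{each set }N_l^{4R}z\text{ is covered by }M\text{ balls }\Sigma^Rz' .
\end{equation}
The constant $M$ does not depend on $R$, which we will choose at the end.

Write $\rho$ for the $\Sigma$-distance, and let $Y$ be a $2R$-net. For $Z\subseteq X$, let $\|Z\|$ be the largest number of points of $Z$ in a ball $\Sigma^Rx$. Note that $\|Y\|\le1$. Define shells
$$\operatorname{Sh}(y,r)=\{z\mid \rho(y,z)\in\{r,r+1\}\},\qquad y\in Y,\quad 2R\le r<3R .$$
We construct sets $X=Z_0\supseteq Z_1\supseteq\cdots$ and the maps $p_i$ by induction.

Suppose that $Z_i$ is given, and let $y\in Y$. If $\gamma x\in\Sigma^{3R}y$ with $\gamma\in L$, then $x\in N_l^{3R}\gamma^{-1}y$. By \eqref{cover}, there are at most $|L|M\|Z_i\|$ such pairs $(x,\gamma)$ with $x\in Z_i$. For each pair, $\gamma x$ lies in at most two of the $R$ shells around $y$. Let $r_i(y)$ be the least radius which minimizes the number of pairs with $\gamma x\in\operatorname{Sh}(y,r_i(y))$. That number is at most $2|L|M\|Z_i\|/R$. Put
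$$Z_{i+1}=\{x\in Z_i\mid \gamma x\in\operatorname{Sh}(y,r_i(y))\text{ for some }\gamma\in L,\ y\in Y\}.$$

Consider a ball $\Sigma^Rx_0$. If a shell around $y$ contains $\gamma x$ for some $x$ in this ball, then
$$y\in\Sigma^{3R}\gamma\Sigma^Rx_0\subseteq N_l^{4R}\gamma x_0 .$$
By \eqref{cover} and $\|Y\|\le1$, there are at most $|L|M$ such points $y$. It follows that
\begin{equation}\label{decay}
\|Z_{i+1}\|\le\frac{2|L|^2M^2}{R}\,\|Z_i\| .
\end{equation}

Now we define $p_i$. By Lemma \ref{greedy}, there is a measurable coloring of $X$ by finitely many integers in which distinct points at distance at most $6R$ have different colors. For $z\in X$, the set
$$Y_i(z)=\{y\in Y\mid\rho(y,z)\le r_i(y)\}$$
is nonempty and has diameter at most $6R$. Let $p_i(z)$ be its point of least color. If $z$ lies in none of the shells $\operatorname{Sh}(y,r_i(y))$, then $Y_i(z')=Y_i(z)$ for all $z'\in\Sigma z$, so $p_i$ is constant on $\Sigma z$. Hence $Z_i\setminus Z_{i+1}\subseteq X_i$.

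Finally, $\|Z_0\|=|\Sigma^R|=O(R^\delta)$. By \eqref{decay}, we get $\|Z_{\delta+1}\|=O(1/R)$. For large $R$ this forces $Z_{\delta+1}=\emptyset$.
\end{proof}

\section{The space of horizontal flats}\label{flats}

\subsection{A cover of the space of flats}
Let $Q$ be a group, let $F\subseteq Q\setminus\{1\}$ be finite and symmetric, and let $m>|F|$.

\begin{defn}
The \textbf{space of flats} $\Omega(F,m)$ is the set of functions $y:Q\to[m]$ with $y(fq)\ne y(q)$ for all $f\in F$ and $q\in Q$. It has the product topology and the $Q$-action $(q'\cdot y)(q)=y(qq')$.
\end{defn}

Since $m>|F|$, a function on a subset of $Q$ which satisfies these inequalities extends, one point at a time, to an element of $\Omega(F,m)$. In particular, this compact space is nonempty.

The next proposition plays the role of the long thin cover. What matters is how little of a flat one must see to locate it in the cover. The proof combines the color reduction of Cole and Vishkin \cite{CV} and Linial \cite{Li} with a compactness argument of the kind in \cite{Be}. For related uses of such algorithms, see \cite{SWY} and \cite{DV}.

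\begin{prop}\label{rule}
Suppose that $D(Q)\le d$, and let $S_0\subseteq Q$. There are finite symmetric sets $B\supseteq S_0$ and $F\subseteq B\setminus\{1\}$, a set $K$ with $1\in K\subseteq B$, and an integer $C$, with the following property. For every $m\ge|F|+2$ there is a function $\lambda:\Omega(F,m)\to\{0,\dots,d\}$ such that:
\begin{itemize}
\item[(i)] $\lambda(y)$ depends only on the restriction of $y$ to $B^{C+2\log^*m}$;
\item[(ii)] if $q_0=1$, $q_j\in S_0q_{j-1}$ for $1\le j\le n$, and $\lambda(q_j\cdot y)$ is the same for all $0\le j\le n$, then $q_n\in K$.
\end{itemize}
\end{prop}
\begin{proof}
Exhaust $Q\setminus\{1\}$ by finite symmetric sets $F_1\subseteq F_2\subseteq\cdots$, and put $\Omega_i=\Omega(F_i,|F_i|+1)$. No element of $F_i$ has a fixed point in $\Omega_i$. So $Q$ acts freely on the compact zero dimensional space $\prod_i\Omega_i$. Since $D(Q)\le d$, this space has a partition into $d+1$ clopen $(S_0,K)$-bounded sets, for some finite $K\ni1$.

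The partition depends on finitely many coordinates. It therefore comes from a function $\lambda'$ on some finite product $\Omega'=\Omega_1\times\dots\times\Omega_t$. Every point of $\Omega'$ lifts to the infinite product, so $\lambda'$ satisfies (ii). Put $F=F_t$. Let $B$ be a finite symmetric set containing $S_0$, $F$, $K$ and all elements of $Q$ whose colors are read by $\lambda'$.

Say that an equivariant map between spaces of colorings has \emph{radius} $r$ if the new color at $q$ depends only on the old colors on $B^rq$. It suffices to construct an equivariant map $\Omega(F,m)\to\Omega'$ of radius $2\log^*m+O(1)$, and to compose it with $\lambda'$.

Put $\mu=|F|+1$ and $u(m)=\lfloor9\mu^2\log m\rfloor$. Take the sets $I_i$ of Lemma \ref{linial}. Given $y\in\Omega(F,m)$, recolor $q$ by the least $i$ such that $I_i$ contains $y(q)$ and misses $y(Fq)$. The points $q$ and $fq$ then get different colors. This defines an equivariant map $\Omega(F,m)\to\Omega(F,u(m))$ of radius $1$.

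Choose $m_0\geq|F|+2$ such that $u(u(m))\le\log m$ for all $m>m_0$. After at most $2\log^*m$ steps, we arrive in $\Omega(F,m_0)$. For each $i\le t$, now go through the $m_0$ color classes in order, giving $q$ the least new color not yet used on $F_iq$. This is an equivariant map $\Omega(F,m_0)\to\Omega_i$ of radius $m_0$. The product of these maps completes the construction.
\end{proof}

\subsection{The flats through a point}\label{through}
Let $X$ be a $G$-system, and let $N$ be as in Section \ref{shrink}. Put $Q=G/N$, and denote images in $Q$ by a bar. For each $q\in\langle\bar S\rangle$, choose a lift $s(q)\in S^{|q|}$, where $|q|$ is the word length with respect to $\bar S$. In particular, $s(1)=1$.

Fix an integer $T\geq1$ with $2T+3\ge k_0$, and put
$$k=2T+3,\qquad\Sigma=N_k,\qquad L=s(\bar S^{T+1}).$$
Let $R$, $p_i$ and $X_i$ be given by Proposition \ref{tiles}. The $i$-th \emph{horizontal flat} through $x$ is the map
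$$\Psi_i(x):\bar S^{T+1}\to X,\qquad\Psi_i(x)(q)=p_i(s(q)x).$$
Part (1) of the next lemma says that moving $x$ only shifts its flat. Part (2) will allow us to color the flats.

\begin{lem}\label{psi}
(1) If $x\in X_i$, $g\in S$ and $q\in\bar S^T$, then $\Psi_i(gx)(q)=\Psi_i(x)(q\bar g)$.\\
(2) If $x\in X$, $f\in\bar S$ and $q,fq\in\bar S^{T+1}$, then
$$\Psi_i(x)(fq)\in N_{k+2}^{6R+1}\,s(f)\,\Psi_i(x)(q).$$
\end{lem}
\begin{proof}
(1) We have $s(q)g=w\,s(q\bar g)$ with $w\in N\cap S^{2T+2}\subseteq\Sigma$. Since $s(q\bar g)\in L$ and $x\in X_i$, the map $p_i$ is constant on $\Sigma s(q\bar g)x$.

(2) We have $s(fq)=w\,s(f)s(q)$ with $w\in N\cap S^{2T+3}=\Sigma$. Therefore
$$\Psi_i(x)(fq)\in\Sigma^{3R}\,w\,s(f)\,\Sigma^{3R}\,\Psi_i(x)(q).$$
Now use $s(f)\Sigma s(f)^{-1}\subseteq N_{k+2}$.
\end{proof}

\section{Proof of the main theorem}

\subsection{An extension theorem}

\begin{thm}\label{ext}
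Let $N$ be a normal subgroup of moderate growth in $G$. Suppose that every finitely generated subgroup of $N$ is virtually abelian of rank at most $\delta$. Then
$$D(G)+1\le(\delta+1)\,(D(G/N)+1).$$
\end{thm}
\begin{proof}
We may assume that $d=D(G/N)$ is finite. Let $X$ be a $G$-system and let $S_0\subseteq G$. We make our choices in the following order.

First apply Proposition \ref{rule} to $Q=G/N$ and $\bar S_0$, obtaining $B$, $F$, $K$ and $C$. Choose $S\supseteq S_0$ with $\bar S\supseteq B$. This determines the number $k_0$ of Section \ref{shrink} and the function $\varphi$ of Proposition \ref{scalefree}.

Next, for $T\geq1$ put $m(T)=\varphi(2T+5)^{|F|}+|F|+1$. This function is tower bounded, so we can fix $T$ with
\begin{equation}\label{T}
C+2\log^*m(T)\le T-4\qquad\text{and}\qquad2T+3\ge k_0 .
\end{equation}
Write $m=m(T)$, and let $\lambda:\Omega(F,m)\to\{0,\dots,d\}$ be given by Proposition \ref{rule}. By \eqref{T}, the value $\lambda(y)$ depends only on the restriction of $y$ to $\bar S^{T-4}$.

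Then take $k$, $\Sigma$, $R$, $p_i$, $X_i$ and $\Psi_i$ as in Subsection \ref{through}.

Finally, for each $f\in F$, apply Proposition \ref{scalefree} to $s(f)\in S\setminus N$ with the parameters $(k+2,6R+1)$. The product of these colorings is a measurable function $c:X\to[m]$ with
$$c(w\,s(f)x)\ne c(x)\qquad\text{for all }f\in F,\ w\in N_{k+2}^{6R+1},\ x\in X .$$
We could fix $m$ before $R$ because the number of colors in Proposition \ref{scalefree} does not depend on $R$.

By Lemma \ref{psi}(2), the function $c\circ\Psi_i(x)$ on $\bar S^{T+1}$ extends to some $y_{i,x}\in\Omega(F,m)$. The value $\lambda(y_{i,x})$ does not depend on the extension, and it is a measurable function of $x$. Let $i(x)$ be the least $i$ with $x\in X_i$, and define
$$\kappa(x)=\big(i(x),\,\lambda(y_{i(x),x})\big)\in\{0,\dots,\delta\}\times\{0,\dots,d\}.$$

\smallskip
\noindent\textbf{Claim} Every fiber of $\kappa$ is $(S_0,\Sigma^{6R}s(K))$-bounded.
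\smallskip

Let $x_j=g_jx_{j-1}$ with $g_j\in S_0$ for $1\le j\le n$, and suppose that $\kappa$ is constant on $x_0,\dots,x_n$. Let $i$ be the common value of $i(x_j)$. Put $q_0=1$ and $q_j=\bar g_j\cdots\bar g_1$. By induction on $n$, we show that $q_n\in K$ and that
\begin{equation}\label{shift}
\Psi_i(x_j)(q)=\Psi_i(x_0)(qq_j)\qquad\text{for }0\le j\le n,\ q\in\bar S^{T-4}.
\end{equation}

The case $n=0$ is clear. For $n>0$, we know that $q_0,\dots,q_{n-1}\in K$. Thus $q_0,\dots,q_n$ all lie in $\bar S_0K\subseteq\bar S^2$. For $q\in\bar S^{T-4}$ and $1\le l\le j\le n$, it follows that $qq_jq_l^{-1}\in\bar S^T$. Since $x_{l-1}\in X_i$, Lemma \ref{psi}(1) gives
$$\Psi_i(x_l)(qq_jq_l^{-1})=\Psi_i(x_{l-1})(qq_jq_{l-1}^{-1}).$$
Combining these equations for $l=j,\dots,1$ yields \eqref{shift}.

By \eqref{shift}, the flats $y_{i,x_j}$ and $q_j\cdot y_{i,x_0}$ agree on $\bar S^{T-4}$. So $\lambda(q_j\cdot y_{i,x_0})=\lambda(y_{i,x_j})$, and this value is the same for all $j\le n$. Proposition \ref{rule}(ii) now gives $q_n\in K$, which completes the induction.

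Putting $q=1$ and $j=n$ in \eqref{shift}, we get $p_i(x_n)=p_i(s(q_n)x_0)$. Hence $x_n\in\Sigma^{6R}s(K)x_0$. The action is free, so $g_n\cdots g_1\in\Sigma^{6R}s(K)$. This proves the Claim, and with it the theorem.
\end{proof}

\subsection{Induction along the derived series}

\begin{prop}\label{finite}
If $G$ is virtually solvable and $h(G)<\infty$, then $D(G)<\infty$.
\end{prop}
\begin{proof}
Choose a solvable normal subgroup $G_0$ of finite index, and use induction on its derived length. If $G_0$ is trivial, then $G$ is finite and $D(G)=0$. Otherwise, let $N$ be the last nontrivial term of the derived series of $G_0$. It is abelian and normal in $G$, and its finitely generated subgroups have rank at most $h(G)$. By Lemma \ref{examples}, it has moderate growth in $G$. We have $D(G/N)<\infty$ by induction, so Theorem \ref{ext} applies.
\end{proof}

\begin{thm}\label{main}
Let a virtually solvable group $G$ act freely and continuously on a nonempty finite dimensional compact metrizable space $X$. Then
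$$\dad(G\curvearrowright X)=\asdim G=h(G).$$
\end{thm}
\begin{proof}
The second equality is Lemma \ref{hirsch}. If $h(G)=\infty$, the first follows from $\dad(G\curvearrowright X)\ge\asdim G$. If $h(G)<\infty$, then $\dad(G\curvearrowright X)$ is finite by Proposition \ref{finite} and Lemma \ref{fd}. It equals $\asdim G$ by Theorem \ref{quote}(1).
\end{proof}

\subsection{Applications}

\begin{cor}\label{borel}
A free Borel action of a virtually solvable group $G$ on a nonempty standard Borel space has Borel asymptotic dimension $h(G)$. Moreover, let $\Gamma$ be a group whose finitely generated subgroups are virtually solvable of finite Hirsch length. Then every free Borel action of $\Gamma$ has a hyperfinite orbit equivalence relation.
\end{cor}
\begin{proof}
A free Borel action is a $G$-system, so its Borel asymptotic dimension lies between $\asdim G$ and $D(G)$. Apply Proposition \ref{finite}, Lemma \ref{hirsch}, and parts (2) and (3) of Theorem \ref{quote}.
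\end{proof}

Let $G$ be finitely generated, and let $G_1\supseteq G_2\supseteq\cdots$ be normal subgroups of finite index with trivial intersection. The associated \emph{box space} is the disjoint union of the Cayley graphs of the groups $G/G_i$, placed at distances tending to infinity. Its asymptotic dimension is at most $d$ exactly when the following holds. For every $r$ and all large $i$, these graphs have $(d+1)$-colorings whose monochromatic $r$-components have diameter bounded independently of $i$.

\begin{cor}\label{box}
Every box space of a finitely generated, residually finite, virtually solvable group $G$ has asymptotic dimension $h(G)$.
\end{cor}
\begin{proof}
For large $i$, the map $G\to G/G_i$ is injective on large balls, so a coloring as above lifts to a coloring of $G$ with uniformly bounded $r$-components. Thus the dimension is at least $\asdim G=h(G)$.

Conversely, suppose that $h(G)<\infty$. The group $G$ acts freely on the compact zero dimensional space $\varprojlim G/G_i$. By Theorem \ref{main}, for every $S$ this space has a partition into $h(G)+1$ clopen $(S,K)$-bounded sets, for some finite $K$. The partition is pulled back from $G/G_i$ for all large $i$. Since paths in $G/G_i$ lift to the inverse limit, this gives the required colorings.
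\end{proof}

Our last application concerns groups that need not be virtually solvable.

\begin{cor}\label{wreath}
Let $Q$ be virtually solvable of finite Hirsch length, and let $H_1,\dots,H_n$ be finite groups. Put $\Gamma=H_1\wr(H_2\wr(\cdots(H_n\wr Q)\cdots))$. Then every free action of $\Gamma$ on a nonempty finite dimensional compact metrizable space has dynamic asymptotic dimension $\asdim\Gamma<\infty$, and every free Borel action of $\Gamma$ is hyperfinite.
\end{cor}
\begin{proof}
The base group of each wreath product is locally finite, and it has moderate growth by Lemma \ref{examples}. Applying Theorem \ref{ext} $n$ times with $\delta=0$ gives $D(\Gamma)\le D(Q)$, which is finite by Proposition \ref{finite}. Now use Lemma \ref{fd} and Theorem \ref{quote}. For part (3) of that theorem, note that an $(S,K)$-bounded set is also $(S,K\cap\langle S\rangle)$-bounded, so finiteness passes to subgroups.
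\end{proof}

\end{document}
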